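\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\re}{\mathbb R}
\newcommand{\z}{\mathbb Z}
\newcommand{\n}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\head}[1]{\begin{center}\textbf{#1}\end{center}}
\newenvironment{pf}[1][Proof]{\noindent{\tt #1.} }{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\title{The discrete fractal uncertainty principle in all dimensions and for arbitrary dilation matrices}
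\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The exact condition under which discrete Cantor sets obey a fractal uncertainty principle is known on the line (Dyatlov and Jin) and in the plane (Cohen). We find it in every dimension, for every expanding integer matrix, and for all closed invariant sets. The norm of the restricted Fourier transform decays exponentially unless one set contains a plane and the other contains a plane parallel to its orthogonal complement. In that case the norm equals one at every level. The proof describes faces of a cone of nonnegative trigonometric polynomials by their zeros, and shows that the relevant faces come from cosets of subgroups. As applications, we obtain an uncertainty principle in $L_2(\re^n)$ and a spectral gap for open quantum baker's maps of any dimension. The examples include the Menger sponge.

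\smallskip
\noindent\textbf{Classification (MSC):} 42B10, 28A80, 43A25, 81Q50
\end{abstract}

\section{Introduction}

\head{1.1. Discrete Cantor sets with a matrix dilation}

A fractal uncertainty principle (FUP) says that a function and its Fourier transform cannot both be concentrated near fractal sets. Such estimates yield spectral gaps for open chaotic systems~\cite{DZ,BD,DJ}; see~\cite{D} for a survey. We study the discrete version introduced by Dyatlov and Jin~\cite{DJ}, allowing a matrix dilation.

Let $M$ be an integer $n\times n$ matrix whose eigenvalues exceed one in modulus, and let $m=|\det M|$. Fix sets of digits $D$ and $D^*$, that is, complete systems of representatives of $\z^n/M\z^n$ and $\z^n/M^T\z^n$. Put
$$
\Gamma_k=M^{-k}\z^n/\z^n,\qquad \Gamma_k^*=M^{-Tk}\z^n/\z^n,
$$
where $M^{-Tk}=(M^T)^{-k}$. These are subgroups of order $m^k$ of the torus $\T^n=\re^n/\z^n$. Every point of $\Gamma_k$ has a unique expansion $\sum_{j=1}^kM^{-j}a_j$ with $a_j\in D$, and similarly for $\Gamma_k^*$. The Fourier transform
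$$
[\cF_kf](y)\ =\ m^{-k/2}\sum_{x\in\Gamma_k}f(x)\,e^{-2\pi i(M^kx,\,y)},\qquad y\in\Gamma_k^*,
$$
is a unitary map from $\ell_2(\Gamma_k)$ to $\ell_2(\Gamma_k^*)$.

Let $\cA\subset D^{\n}$ be a \emph{subshift}, i.e., a nonempty closed set mapped into itself by the left shift. It defines two subsets of the torus:
$$
X=\Bigl\{\sum_{j=1}^\infty M^{-j}a_j:\ a\in\cA\Bigr\},\qquad
X_k=\Bigl\{\sum_{j=1}^k M^{-j}a_j:\ a\in\cA\Bigr\}\subset\Gamma_k .
$$
The set $X$ is compact and $MX\subset X$. Every nonempty compact invariant set arises in this way. \emph{Cantor sets} correspond to $\cA=A^{\n}$ with an alphabet $A\subset D$. A second subshift $\cB\subset(D^*)^{\n}$ and the matrix $M^T$ define $Y$ and $Y_k\subset\Gamma_k^*$. We say that \emph{the FUP holds} if the numbers
\begin{equation}\label{eq.r}
r_k\ =\ \bigl\|\one_{Y_k}\,\cF_k\,\one_{X_k}\bigr\|
\end{equation}
decay exponentially. The trivial bound $r_k^2\le |X_k||Y_k|\,m^{-k}$ gives this only for thin sets. Two cases are well understood.

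\medskip
\noindent\textbf{Theorem A.} {\em Let $M=bI$, and let $X,Y$ be Cantor sets with proper alphabets in $\{0,\ldots,b-1\}^n$. If $n=1$, the FUP holds~{\rm\cite{DJ}}. If $n=2$, it holds unless $X$ contains a line and $Y$ contains an orthogonal line~{\rm\cite{C1}}.}
\medskip

The planar statement answered a question of Dyatlov~\cite{D}. In higher dimensions there are sufficient conditions, proved for general subsets of $\re^n$. Han and Schlag~\cite{HS} treat sets of product type. The estimates of~\cite{CT,BLT} improve on the trivial bound, and give decay when the two dimensions add up to about $n$ or less. Cohen~\cite{C2} proved the FUP when one set is porous on balls and the other is porous on lines. None of these results covers two large sets that both contain lines, such as two Menger sponges.

\head{1.2. The criterion}

We prove in Theorem~\ref{th.main} that, for all $n$, $M$, $\cA$, $\cB$,

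\smallskip
\noindent{\em the FUP fails if and only if there is a linear subspace $V\subset\re^n$ such that $X$ contains a translate of $V$ and $Y$ contains a translate of $V^\perp$.}
\smallskip

\noindent The subspace can be chosen rational and invariant under a power of $M$. So if no power of $M$ has a nontrivial rational invariant subspace, the FUP holds for all proper invariant sets. To our knowledge, no such criterion was known for $n\ge3$ or for a non-diagonal matrix. We recall a recent preprint on planar diagonal dilations (Bedford--McMullen carpets), and claim no novelty for that case.

The approach has a parallel in the work of Protasov and Zaitseva~\cite{PZ} on the regularity of anisotropic refinable functions. They read a growth rate from a face of the cone of nonnegative trigonometric polynomials and describe that face by its common zeros. For tile B-splines they show that an exceptional face forces a cylinder parallel to a rational invariant subspace. Faces and rational subspaces also appear in our treatment of the norms~(\ref{eq.r}). No theorem of~\cite{PZ} is assumed.

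\head{1.3. Open quantum maps}

The norms~(\ref{eq.r}) were introduced to bound the eigenvalues of quantized open baker's maps. Theorem~A gives a spectral gap for these maps in dimensions one and two~\cite{DJ,C1}. In Section~\ref{s.appl} we obtain the gap in every dimension, with self-affine tiles in place of cubes. We also derive an uncertainty principle in $L_2(\re^n)$.

\head{1.4. Notation}

We write $e(t)=e^{2\pi it}$. The letter $C$ denotes positive constants independent of $k$. Fix $\lambda\in(0,1)$ with $\|M^{-j}\|\le C\lambda^j$ for $j\ge0$. Then $X_k$ lies within distance $C\lambda^k$ of $X$, and the same holds for $Y_k$ and $Y$. We denote by $G\subset\re^n$ the compact set of all sums $\sum_{j\ge1}M^{-j}a_j$, $a_j\in D$, and define $G^*$ likewise.

A subspace $L\subset\re^n$ is \emph{rational} if it is spanned by integer vectors. Its image in $\T^n$ is then a subtorus $\T(L)$. It is \emph{$M$-periodic} if, in addition, $M^sL=L$ for some $s\ge1$, called a period. A \emph{plane parallel to $V$} is the image in $\T^n$ of a translate of the subspace $V$. The cases $V=\{0\}$ and $V=\re^n$ are allowed.

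For a closed subgroup $K\subset\T^n$, we put $\Ann K=\{v\in\z^n:(v,K)\subset\z\}$. For a subgroup $H\subset\Gamma_k$, we put $H^\perp=\{y\in\Gamma_k^*:(M^kH,y)\subset\z\}$. The \emph{density} of a set $E$ in a finite set $F$ is $|E\cap F|/|F|$.

\section{A roadmap to the criterion}

\head{2.1. The line and the plane: the known proofs}

The numbers $r_k$ are submultiplicative~\cite{DJ}. So one only has to exclude, for a single $k$, a nonzero function $f$ supported on $X_k$ with $\cF_kf$ supported on $Y_k$. On the line this is done by counting roots of a polynomial. In the plane, Cohen~\cite{C1} multiplies $f$ by a trigonometric polynomial of low degree that leaves only a part of the support lying on one line. This moves the support of $\cF_kf$ very little, and the new transform has constant modulus along the orthogonal direction. The multiplier is constructed from the bounds of Ruppert~\cite{R} and of Beukers and Smyth~\cite{BS} for torsion points on curves.

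\head{2.2. Why are higher dimensions harder?}

For $n\ge3$, the zero set of a polynomial can contain many cosets of subtori of different dimensions. Their number and complexity grow with $k$, and one of them has to be separated from all the others. A non-scalar matrix adds a second difficulty: the direction of a plane changes from one scale to the next.

\head{2.3. The solution in four steps}

\textbf{Step 1.} To a finite set $S$ we attach the face formed by the sums of squares that vanish on $S$. In~\cite{PZ} the relevant face is invariant under a transition operator. Here the degrees grow with $k$, so we ask for a different property: every subset of $S$ that is not too small must define the same face. We call such a set \emph{rigid}. Repeating Cohen's multiplication makes the support of $f$ rigid (Lemma~\ref{l.reduce}).

\textbf{Step 2.} The face of a rigid set is the face of a coset of a subgroup (Theorem~\ref{th.rigid}). This is the main point. Its proof uses Galois conjugation, as do the classical arguments on sums of roots of unity~\cite{Mann,BS}, but needs no algebraic geometry.

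\textbf{Step 3.} Hence, for \emph{any} $f\ne0$ there is a subgroup $H$ such that $\supp f$ has density at least $k^{-C}$ in a coset of $H$, while $\supp\cF_kf$ passes close to every point of a coset of $H^\perp$ (Theorem~\ref{th.inverse}).

\textbf{Step 4.} As $k\to\infty$, the cosets of $H^\perp$ produce a plane in $Y$. By invariance we can enlarge its direction to a periodic subspace $L^\perp$. If $X$ had no plane parallel to $L$, the density in Step~3 would be exponentially small.

\section{Auxiliary results. Planes in invariant sets}\label{s.aux}

The first lemma is the argument of~\cite{DJ} written for a matrix dilation.

\begin{lemma}\label{l.sub}
We have $r_{k+l}\le r_kr_l$. Hence either $r_k=1$ for all $k$, or the FUP holds.
\end{lemma}
\begin{pf}
Split the expansions as $x=u+M^{-k}v$ and $y=w+M^{-Tl}t$, where $u,t$ have $k$ digits and $v,w$ have $l$ digits. Then
$$
(M^{k+l}x,y)\ \equiv\ (M^ku,t)+(v,t)+(M^lv,w)\pmod 1 .
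$$
Thus $\cF_{k+l}$ is the composition of $\cF_k$ in the variable $u$, multiplication by $e(-(v,t))$, and $\cF_l$ in the variable $v$. In these coordinates $X_{k+l}\subset X_k\times X_l$ and $Y_{k+l}\subset Y_l\times Y_k$. The cutoff in $v$ commutes with the first two operations, and the cutoff in $t$ with the last two. This gives the inequality. The dichotomy follows because $r_k\le1$.
\end{pf}

The next fact is standard.

\begin{lemma}\label{l.limit}
Every sequence of closed subgroups of $\T^n$ has a subsequence $K_i$ contained in a closed subgroup $K$ such that each point of $K$ is a limit of points $g_i\in K_i$.
\end{lemma}
\begin{pf}
Choose a subsequence along which the indicators of $\Ann K_i$ converge pointwise on $\z^n$. The limit is the indicator of a subgroup, which equals $\Ann K$ for a closed subgroup $K$. Since $\Ann K$ is finitely generated, it lies in $\Ann K_i$ for large $i$, and then $K_i\subset K$. The indicators are the Fourier coefficients of the Haar measures. So the Haar measure of $K_i$ converges weakly to that of $K$, and each open set meeting $K$ meets $K_i$ for large $i$.
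\end{pf}

The following two propositions are stated for $X$ and $M$. They apply equally to $Y$ and $M^T$. They play the role of the results on tile cylinders in~\cite[Section~6]{PZ}.

\begin{prop}\label{p.periodic}
If $X$ contains a plane parallel to $V$, then it contains a plane parallel to an $M$-periodic subspace $L\supset V$.
\end{prop}
\begin{pf}
Consider the rational subspaces $W$ such that $X$ contains a plane parallel to $W$ and $W\supset M^jV$ for some $j\ge0$. This family is nonempty, because the closure of a plane is a coset of a subtorus. It is mapped into itself by $M$. Take a member $W$ of maximal dimension.

Suppose the subspaces $M^iW$, $i\ge0$, are pairwise distinct. Apply Lemma~\ref{l.limit} to the tori $\T(M^iW)$. Since $X$ is compact, it contains a translate of the limit group $K$. The identity component of $K$ contains infinitely many of these tori. Its direction is therefore a member of the family of larger dimension, a contradiction.

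Thus $M^sW=W$ for some $s\ge1$. If $W\supset M^jV$, take $L=M^{-j}W$. This subspace equals $M^{(s-1)j}W$, so it belongs to the family.
\end{pf}

Let $L$ have period $s$. For $k$ divisible by $s$, put
$$
\Gamma_k(L)\ =\ \Gamma_k\cap\T(L)\ =\ M^{-k}(\z^n\cap L)\,/\,(\z^n\cap L).
$$
This is the kernel of $M^k$ on $\T(L)$. Its order is $|\det(M^k|_L)|$.

\begin{prop}\label{p.cosets}
Let $L$ be $M$-periodic with period $s$.

\noindent{\rm(a)} If $X$ contains a plane parallel to $L$, then $X_k$ contains a coset of $\Gamma_k(L)$ for every $k$ divisible by $s$.

\noindent{\rm(b)} Otherwise there is a multiple $l$ of $s$ with the following property. For every $k$ divisible by $l$, the density of $X_k$ in each coset of $\Gamma_k(L)$ is at most $(1-m^{-l})^{k/l}$.
\end{prop}
\begin{pf}
(a) Let $N(x)$ be the number of sequences $a\in\cA$ that represent the point $x\in\T^n$. This number is finite. Indeed, lift $x$ to $\re^n$. For such a sequence, the vector $\sum_{j\le k}M^{k-j}a_j$ is congruent modulo $M^k\z^n$ to an integer point of $M^kx-G$. So at most $C$ prefixes of each length $k$ occur, and $N(x)\le C$.

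Let $\cC$ be the union of all planes in $X$ parallel to $L$. It is compact and $M^s\cC\subset\cC$. The set $\cC_\infty=\bigcap_{j\ge0}M^{sj}\cC$ is a nonempty union of such planes, and $M^s\cC_\infty=\cC_\infty$ by compactness. Choose $x\in\cC_\infty$ with the least value of $N(x)$. Note that $N(x)\ge1$.

Given $k$, take $x'\in\cC_\infty$ with $M^kx'=x$. The set $x'+\Gamma_k(L)$ lies in $\cC_\infty$, so its points are represented by at least $|\Gamma_k(L)|\,N(x)$ sequences from $\cA$. For each of these sequences, the tail $(a_{k+1},a_{k+2},\ldots)$ belongs to $\cA$ and represents $x$. Hence one tail is shared by at least $|\Gamma_k(L)|$ of them. Their prefixes give distinct points of $X_k$. All these points lie in one translate of $\Gamma_k(L)$, so they fill it.

\smallskip
(b) The groups $\Gamma_k(L)$ become dense in $\T(L)$ as $k\to\infty$. If every $X_k$ with $s\mid k$ contained a coset of $\Gamma_k(L)$, then $X$ would contain a translate of $\T(L)$. So there is a multiple $l$ of $s$ such that $X_l$ contains no coset of $\Gamma_l(L)$.

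Let $l\mid k$. Multiplication by $M^l$ deletes the first $l$ digits, and so maps $X_{k+l}$ into $X_k$. It maps a coset of $\Gamma_{k+l}(L)$ onto a coset of $\Gamma_k(L)$, and the fibres are cosets of $\Gamma_l(L)$. The points of one fibre have the same last $k$ digits. Their first $l$ digits therefore run through a coset of $\Gamma_l(L)$ in $\Gamma_l$. At least one point of that coset is outside $X_l$, so $X_{k+l}$ has density at most $1-m^{-l}$ in the fibre. Induction on $k/l$, starting from $k=0$, completes the proof.
\end{pf}

\section{Faces of polynomial cones and rigid sets}\label{s.faces}

For a finite set $\Omega\subset\z^n$, let $\cP_\Omega$ be the complex linear span of the functions $e((b,x))$, $b\in\Omega$. For $S\subset\T^n$, let $\cP_\Omega(S)$ be the subspace of polynomials that vanish on $S$. The sums $\sum_i|p_i|^2$ with $p_i\in\cP_\Omega$ form a cone of nonnegative polynomials, and those vanishing on $S$ form a face of it. Such a sum lies in this face exactly when all $p_i\in\cP_\Omega(S)$. So the face and the space $\cP_\Omega(S)$ determine each other, and we work with the latter.

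Let $0<\eta<1$. A nonempty finite set $S$ is \emph{$\eta$-rigid} with respect to $\Omega$ if
$$
\cP_\Omega(S')=\cP_\Omega(S)\qquad\text{for all } S'\subset S\ \text{ with }\ |S'|\ge\eta|S| .
$$

\begin{lemma}\label{l.reduce}
Let $f\ne0$ be a function on $\T^n$ with finite support. There is a product $F$ of at most $\eta^{-1}\log|\supp f|$ polynomials from $\cP_\Omega$ such that $Ff\ne0$ and the support of $Ff$ is $\eta$-rigid.
\end{lemma}
\begin{pf}
If $S=\supp f$ is not rigid, some $p\in\cP_\Omega$ vanishes at $\eta|S|$ or more points of $S$, but not at all of them. Then $pf\ne0$ and $|\supp pf|\le e^{-\eta}|S|$. Repeat this until the support is rigid.
\end{pf}

\begin{theorem}\label{th.rigid}
Let $S\subset m^{-k}\z^n/\z^n$ be $\eta$-rigid with respect to $\Omega$, where $\eta=1/(km^n)$. Let $H$ be the group generated by $S-S$. If the frequencies of a set $E\subset\Omega$ define pairwise distinct characters of $H$, then the functions $e((b,x))$, $b\in E$, are linearly independent on $S$.
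\end{theorem}

Equivalently, $S$ defines the same face as the whole coset $S+H$.
\medskip

\begin{pf}
Suppose the assertion fails, and take a minimal set $E$ for which it fails. Then $|E|\ge2$. The linear relations between these functions on $S$ form a one-dimensional space, and a nonzero relation has no zero coefficients. Fix $b_0\in E$ and put $z_b(x)=e((b-b_0,x))$. There is exactly one relation
\begin{equation}\label{eq.rel}
\sum_{b\in E}c_b\,z_b(x)=0\quad(x\in S),\qquad c_{b_0}=1 .
\end{equation}
The numbers $c_b$ are algebraic, since they form the unique solution of a linear system with algebraic coefficients.

We construct sets $S=S_k\supset S_{k-1}\supset\cdots\supset S_1$ such that
\begin{equation}\label{eq.ind}
|S_j|\ \ge\ \tfrac jk\,|S|\qquad\text{and}\qquad z_b^{\,m^j}\ \text{is constant on }S_j\ \text{for each }b\in E .
\end{equation}
For $j=k$ this holds because $z_b^{m^k}=1$ on $S$.

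Let $S_j$ be given, with $j\ge2$. Fix $x_0\in S_j$ and put
$$
w_b(x)=z_b(x)/z_b(x_0),\qquad c'_b=c_b\,z_b(x_0),\qquad \theta_b(x)=w_b(x)^{m^{j-1}} .
$$
For $x\in S_j$, the number $w_b(x)$ is an $m^j$th root of unity, and $\theta_b(x)$ is an $m$th root of unity. The integer $1+m^{j-1}$ is coprime to $m$. So there is an automorphism $\tau$ of the field of algebraic numbers with $\tau(\zeta)=\zeta^{1+m^{j-1}}$ for all $m^j$th roots of unity $\zeta$. Applying $\tau$ to the identity $\sum c'_bw_b(x)=0$ gives
\begin{equation}\label{eq.conj}
\sum_{b\in E}\tau(c'_b)\,\theta_b(x)\,w_b(x)=0,\qquad x\in S_j .
\end{equation}

Divide $S_j$ into classes according to the value of the vector $\theta(x)=(\theta_b(x))_{b\in E}$. This vector is the restriction of a homomorphism from the lattice generated by $E-b_0$ to the group of $m$th roots of unity. The lattice has rank at most $n$, so there are at most $m^n$ classes.

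Call a class large if it has at least $\eta|S|$ points, and let $\theta$ be the value on a large class. By~(\ref{eq.conj}), the polynomial
$$
e((b_0,x))\sum_{b\in E}\tau(c'_b)\,\theta_b\,w_b(x)\ \in\ \cP_\Omega
$$
vanishes on that class. By rigidity it vanishes on $S$. Since $\tau(c'_{b_0})\theta_{b_0}=1$, the uniqueness of~(\ref{eq.rel}) gives $\tau(c'_b)\theta_b=c'_b$ for all $b\in E$. As $c_b'\ne0$, these equations determine $\theta$. Hence \emph{at most one class is large}.

The classes that are not large contain at most $m^n\eta|S|=|S|/k$ points in total. Since $|S_j|\ge2|S|/k$, a large class exists, and it has at least $(j-1)|S|/k$ points. Take it as $S_{j-1}$. Each $\theta_b$ is constant on it, so~(\ref{eq.ind}) holds for $j-1$.

Finally, take $b\in E\setminus\{b_0\}$. The function $z_b$ has at most $m$ values on $S_1$. So it takes some value $c$ at no fewer than $|S|/(km)\ge\eta|S|$ points. By rigidity, the polynomial $e((b,x))-c\,e((b_0,x))$ vanishes on all of $S$. Then $b$ and $b_0$ define the same character of $H$, a contradiction.
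\end{pf}

\section{The uncertainty principle for an arbitrary dilation matrix}\label{s.main}

\head{5.1. The supports of a function and of its transform}

The next theorem applies to all functions. Invariant sets play no part in it.

\begin{theorem}\label{th.inverse}
There is a constant $C$ with the following property. For every sufficiently large $k$ and every nonzero function $f$ on $\Gamma_k$, there is a subgroup $H\subset\Gamma_k$ such that

\noindent{\rm(a)} $\supp f$ has density at least $k^{-C}$ in some coset of $H$;

\noindent{\rm(b)} some coset of $H^\perp$ lies in the $C/k$-neighbourhood of $\supp\cF_kf$ in $\T^n$.
\end{theorem}
\begin{pf}
Let $l$ be the least integer with $\lambda^l\le k^{-3}$. Then $m^l\le k^C$, and $l<k$ for large $k$. Put
$$
\Omega=\Bigl\{\sum_{j=l+1}^k(M^T)^{k-j}b_j:\ b_j\in D^*\Bigr\},\qquad \eta=\frac1{km^n}.
$$
By Lemma~\ref{l.reduce}, there is a product $F$ of at most $k^2m^n\log m$ polynomials from $\cP_\Omega$ such that $g=Ff\neq0$ has an $\eta$-rigid support $S\subset\supp f$. Let $H$ be the group generated by $S-S$.

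The matrix $mM^{-1}$ has integer entries, so $\Gamma_k\subset m^{-k}\z^n/\z^n$ and Theorem~\ref{th.rigid} applies. The group $\z^n/(M^T)^k\z^n$ is covered by $m^l$ translates of $\Omega$, and its elements give all $|H|$ characters of $H$. Hence $\Omega$ gives at least $m^{-l}|H|$ distinct characters. The corresponding functions are linearly independent on $S$, so $|S|\ge m^{-l}|H|$. Since $S$ lies in a coset of $H$, this proves~(a).

Multiplying a function by $e((b,x))$ translates its transform by $M^{-Tk}b$. For $b\in\Omega$, this vector has length at most $C\lambda^l\le Ck^{-3}$. Therefore $\supp\cF_kg$ lies in the $C/k$-neighbourhood of $\supp\cF_kf$. Since $g$ is supported on a coset of $H$, the function $|\cF_kg|$ is constant on cosets of $H^\perp$. It is not identically zero, and (b) follows.
\end{pf}

\head{5.2. The main result}

\begin{theorem}\label{th.main}
For every expanding integer matrix $M$, all digit sets $D,D^*$, and all subshifts $\cA,\cB$, the following are equivalent:

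\noindent{\rm1)} the FUP fails;

\noindent{\rm2)} $r_k=1$ for all $k$;

\noindent{\rm3)} for some linear subspace $V\subset\re^n$, the set $X$ contains a plane parallel to $V$ and the set $Y$ contains a plane parallel to $V^\perp$;

\noindent{\rm4)} condition {\rm3)} holds with an $M$-periodic subspace.
\end{theorem}

We record two consequences before giving the proof.

\begin{cor}\label{c.irr}
Suppose that the characteristic polynomial of $M^s$ is irreducible over $\mathbb Q$ for every $s\ge1$. Then the FUP holds whenever each of $\cA,\cB$ omits at least one finite word.
\end{cor}
\begin{pf}
The only periodic subspaces are $\{0\}$ and $\re^n$, so condition 4) means that $X=\T^n$ or $Y=\T^n$. By Proposition~\ref{p.cosets}(a), this forces all words to occur in the corresponding subshift.
\end{pf}

\begin{cor}\label{c.scalar}
Let $M=bI$, and let $X,Y$ be Cantor sets with alphabets $A,B\subset(\z/b\z)^n$. If the FUP fails, then for some $d$ the set $A$ contains a coset of a subgroup isomorphic to $(\z/b\z)^d$, and $B$ contains a coset of a subgroup isomorphic to $(\z/b\z)^{n-d}$.
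\end{cor}
\begin{pf}
Every rational subspace has period one. Apply Proposition~\ref{p.cosets}(a) with $k=1$ to the two subspaces in condition~4).
\end{pf}

\begin{pf}[Proof of Theorem~\ref{th.main}]
Conditions 1) and 2) are equivalent by Lemma~\ref{l.sub}. Clearly 4) implies 3). If 3) holds, Proposition~\ref{p.periodic} gives a plane in $X$ parallel to a periodic subspace $L\supset V$. Since $L^\perp\subset V^\perp$, we get 4).

\smallskip
$4)\Rightarrow2)$. Let $M^sL=L$, so that $(M^T)^sL^\perp=L^\perp$. For $k$ divisible by $s$, Proposition~\ref{p.cosets}(a) gives cosets
$$
x_0+H\subset X_k,\quad y_0+H'\subset Y_k,\qquad H=\Gamma_k\cap\T(L),\quad H'=\Gamma_k^*\cap\T(L^\perp).
$$
We have $H'\subset H^\perp$. Moreover,
$$
|H|\,|H'|\ =\ \bigl|\det(M^k|_L)\bigr|\cdot\bigl|\det((M^T)^k|_{L^\perp})\bigr|\ =\ m^k,
$$
so $H'=H^\perp$. The transform of the function $\one_{x_0+H}(x)\,e((M^kx,y_0))$ is therefore supported on $y_0+H'$. Hence $r_k=1$ for these $k$, and by Lemma~\ref{l.sub} for all $k$.

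\smallskip
$2)\Rightarrow4)$. For each $k$ there is a nonzero $f$ supported on $X_k$ with $\cF_kf$ supported on $Y_k$. We let $k$ run through large factorials, so that every fixed integer eventually divides $k$. Theorem~\ref{th.inverse} gives subgroups $H_k\subset\Gamma_k$ and points $y_k$ such that

\smallskip
(i) $X_k$ has density at least $k^{-C}$ in a coset of $H_k$;

(ii) $y_k+H_k^\perp$ lies within distance $C/k$ of $Y$.

\smallskip\noindent
Pass to a subsequence along which $y_k$ converges and Lemma~\ref{l.limit} applies to the groups $H_k^\perp$. Let $K$ be the limit group. By~(ii), $Y$ contains a translate of $K$.

Put $\cL=\Ann K$, and let $U$ be the linear span of $\cL$. Then $K\supset\T(U^\perp)$. By Proposition~\ref{p.periodic}, $Y$ contains a plane parallel to an $M^T$-periodic subspace $W\supset U^\perp$. Its complement $L=W^\perp$ is $M$-periodic and lies in $U$. It remains to find a plane in $X$ parallel to $L$.

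Since $H_k^\perp\subset K$, we have $\cL\subset\Ann H_k^\perp$. By duality in the finite group $\Gamma_k$, this means that $M^{-k}\cL\subset H_k$ modulo $\z^n$. The lattice $\cL$ has finite index in $\z^n\cap U$. Hence $\cL\cap L$ has a finite index $\iota$ in $\z^n\cap L$, and $\iota$ does not depend on $k$.

Let $k$ be large enough to be divisible by a period of $L$. Denote by $R_k$ the image of $M^{-k}(\cL\cap L)$ in $\T^n$. It is a subgroup of $H_k$, and it is a subgroup of index at most $\iota$ in $\Gamma_k(L)$. By~(i) and averaging, $X_k$ has density at least $k^{-C}$ in some coset of $R_k$. Therefore it has density at least $k^{-C}/\iota$ in some coset of $\Gamma_k(L)$.

This holds for arbitrarily large factorials $k$, which is incompatible with the exponential bound of Proposition~\ref{p.cosets}(b). So $X$ contains a plane parallel to~$L$.
\end{pf}

\section{Applications}\label{s.appl}

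In this section, points of $\Gamma_k$ and $\Gamma_k^*$ are identified with their finite expansions in $\re^n$.

\head{6.1. The uncertainty principle in $L_2(\re^n)$}

Let $\widetilde X,\widetilde Y\subset\re^n$ be the sets of infinite sums that define $X,Y$, before reduction modulo $\z^n$. Let $\mathbb B$ be the unit ball, and put $\widehat\varphi(\xi)=\int\varphi(x)e(-(x,\xi))\,dx$.

\begin{cor}\label{c.cont}
Suppose that condition {\rm3)} of Theorem~\ref{th.main} fails. Then there is $\beta>0$ such that, for all $k$ and all $\varphi\in L_2(\re^n)$ supported on $\widetilde X+M^{-k}\mathbb B$,
$$
\|\widehat\varphi\|_{L_2((M^T)^k\widetilde Y+\mathbb B)}\ \le\ C\,e^{-\beta k}\,\|\varphi\|_2 .
$$
\end{cor}
\begin{pf}
The two sets are contained in $X_k+M^{-k}(G+\mathbb B)$ and $(M^T)^kY_k+G^*+\mathbb B$. Cover $G+\mathbb B$ and $G^*+\mathbb B$ by finitely many disjoint half-open unit cubes. It suffices to treat one pair of cubes $Q,Q^*$. For $y\in Y_k$ and $t\in Q^*$,
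\begin{multline*}
\widehat\varphi\bigl((M^T)^ky+t\bigr)=m^{-k}\int_Q e\bigl(-(u,\,y+M^{-Tk}t)\bigr)\\
\times\sum_{x\in X_k}\varphi(x+M^{-k}u)\,e(-(x,t))\,e(-(M^kx,y))\,du .
\end{multline*}
Fix $t$. By the Minkowski and Cauchy--Schwarz inequalities, the $\ell_2$-norm in $y$ is at most
$$
m^{-k/2}\,r_k\Bigl(\int_Q\sum_{x\in X_k}|\varphi(x+M^{-k}u)|^2\,du\Bigr)^{1/2}\ =\ r_k\|\varphi\|_2 .
$$
Square this, integrate over $t\in Q^*$, and apply Theorem~\ref{th.main}.
\end{pf}

\head{6.2. The spectral gap of open baker's maps}

Assume that $D$ and $D^*$ contain zero and that $G,G^*$ have Lebesgue measure one. Then $G$ is the closure of its interior, and its integer translates tile $\re^n$~\cite{LW}. So $\operatorname{int}G$ does not meet $G+z$ for $z\in\z^n\setminus\{0\}$. Since $\Gamma_k\subset G$, every point of $M^{-k}\z^n\cap\operatorname{int}G$ belongs to $\Gamma_k$. The same holds for $G^*$. For $M=bI$ with the standard digits, both tiles are the unit cube.

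Take a nonempty alphabet $A\subset D$ and an injection $a\mapsto a^*$ from $A$ to $D^*$, with image $A^*$. Take smooth functions $\chi,\chi^*$ with values in $[0,1]$ and compact supports in $\operatorname{int}G$ and $\operatorname{int}G^*$ respectively. Define $V_k:\ell_2(\Gamma_k)\to\ell_2(\Gamma_k^*)$ by
$$
[V_kf]\bigl(M^{-T}(a^*+t)\bigr)=\chi^*(t)\,\cF_{k-1}\bigl[\chi(\cdot)\,f(M^{-1}(a+\cdot))\bigr](t)
$$
for $a\in A$ and $t\in\Gamma^*_{k-1}$, and by zero at the remaining points. The \emph{open quantum baker's map} is $U_k=\cF_k^{-1}V_k$. Clearly $\|U_k\|\le1$. Let $X,Y$ be the Cantor sets with alphabets $A,A^*$.

\begin{theorem}\label{th.gap}
If condition {\rm3)} of Theorem~\ref{th.main} fails, then the spectral radii satisfy
$$
\limsup_{k\to\infty}\rho(U_k)\ \le\ \lim_{k\to\infty}r_k^{1/k}\ <\ 1 .
$$
\end{theorem}
\begin{pf}
The second inequality is Theorem~\ref{th.main}. For the first we follow the propagation argument of~\cite{DJ}. Call a quantity negligible if it is $O(e^{-ck})$ for every $c$. Put $R=e^{\varepsilon k}$, where $\varepsilon>0$ and $e^\varepsilon\lambda<1$.

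Let $x=M^{-1}(a+u)$ with $a\in D$ and $u\in\Gamma_{k-1}$. The matrix entry $U_k(x',x)$ is zero unless $a\in A$. For $a\in A$, Poisson summation in $t$ gives
$$
|U_k(x',x)|\ \le\ \chi(u)\sum_{z\in\z^n}\bigl|\widehat{\chi^*}\bigl(M^{k-1}(u-x'+z)\bigr)\bigr| .
$$
Suppose $\chi(u)\ne0$ and one of these arguments has length at most $R$. For large $k$, the point $x'-z$ is then in $\operatorname{int}G$, so $z=0$. Since $\widehat{\chi^*}$ decays rapidly, all entries with $|M^{k-1}(u-x')|>R$ are negligible. Replace them by zero and call the new matrix $U'$. Then $\|U_k^k-(U')^k\|$ is negligible.

If the column $x$ of $(U')^k$ is nonzero, there is a chain $x=x_0,x_1,\ldots,x_k$ in $\Gamma_k$ with
$$
x_i=M^{-1}(a_{i+1}+x_{i+1})+M^{-k}w_i,\qquad a_{i+1}\in A,\quad|w_i|\le R .
$$
Iterating, we get $x\in X_k+CR\,M^{-k}\mathbb B$. So $x$ belongs to a set $X^+\subset\Gamma_k$ that is a union of $O(R^n)$ translates of $X_k$. Thus $U_k^k-U_k^k\one_{X^+}$ is negligible.

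The operator $\cF_kU_k^*\cF_k^{-1}$ is the complex conjugate of a baker's map with the roles of $(M,A,\chi)$ and $(M^T,A^*,\chi^*)$ exchanged. Applying the same argument to it and taking adjoints, we see that $U_k^k-\cF_k^{-1}\one_{Y^+}\cF_kU_k^k$ is negligible. Here $Y^+$ is a union of $O(R^n)$ translates of $Y_k$.

Fix $\delta>0$, and let $U_kv=\mu v$ with $\|v\|=1$ and $|\mu|\ge\delta$. Up to negligible errors, the two estimates give $|\mu|^k\le\|\one_{X^+}v\|$ and $v=\cF_k^{-1}\one_{Y^+}\cF_kv$. Translating $X_k$ or $Y_k$ does not change the norm~(\ref{eq.r}). Hence, up to a negligible error,
$$
|\mu|^k\ \le\ \|\one_{Y^+}\cF_k\one_{X^+}\|\ \le\ CR^{2n}r_k .
$$
Take $k$th roots and let $k\to\infty$. Then let $\varepsilon$ and $\delta$ tend to zero.
\end{pf}

\section{Examples}

\begin{ex}[Menger sponges]\label{ex.menger}
{\em Let $M=3I$ and $0\le d<n$. Let $A_d$ consist of the digits from $\{0,1,2\}^n$ that have at most $d$ coordinates equal to $1$. For the Cantor sets with alphabets $A_d$ and $A_{d'}$, \emph{the FUP holds if and only if $d+d'<n$}.

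Indeed, the Cantor set of $A_d$ contains every coordinate subspace of dimension at most $d$. So condition 3) holds when $d+d'\ge n$. On the other hand, an affine subspace of $\mathbb F_3^n$ of dimension $d+1$ projects onto some $d+1$ coordinates surjectively. It therefore contains a point with $d+1$ ones and cannot lie in $A_d$. Corollary~\ref{c.scalar} now gives the FUP when $d+d'<n$.

For $n=3$ and $d=d'=1$, both sets are the classical Menger sponge. The trivial bound for $r_k$ is $(20/\sqrt{27})^k$. Both sets contain lines, so the theorem of~\cite{C2} does not apply. Nevertheless, $r_k$ decays exponentially and the corresponding baker's map has a spectral gap.}
\end{ex}

\begin{ex}[A non-isotropic dilation]
{\em Let
$$
M=\begin{pmatrix}3&1\\1&2\end{pmatrix},\qquad D=D^*=\{0,1,2,3,4\}\times\{0\}.
$$
The eigenvalues are $(5\pm\sqrt5)/2$. For every $s\ge1$, their $s$th powers are distinct Galois conjugates, so the characteristic polynomial of $M^s$ is irreducible. By Corollary~\ref{c.irr}, the FUP holds for any two proper subshifts, however close their entropies are to $\log5$.}
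\end{ex}

\begin{remark}
{\em The proof of Theorem~\ref{th.main} uses compactness and gives no explicit decay rate. By Lemma~\ref{l.sub}, any single value $r_k<1$ provides one. Corollary~\ref{c.cont} concerns invariant sets at the scales $M^{-k}$. We do not prove the corresponding statement for intermediate scales or for general porous subsets of $\re^n$.}
\end{remark}

\end{document}
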